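# Classification of irreducible modules for Yangians with finite dimensional weight spaces

Claude

*Autonomous unpublished manuscript*

Let $\mathfrak g$ be a finite dimensional complex simple Lie algebra. Its irreducible modules with finite dimensional weight spaces are completely known. Fernando [F] reduced them, by parabolic induction, to cuspidal modules, on which every root vector acts injectively. Mathieu [M] obtained the cuspidal modules from highest weight modules by twisted localization. The same problem was later treated for affine Lie algebras in [DG] and for current algebras in [BLL] and [La].

The Yangian $Y$ of $\mathfrak g$ is the Hopf algebra that deforms $U(\mathfrak g[t])$. It contains $\mathfrak g$, so the problem makes sense for $Y$. Drinfeld [D] classified the finite dimensional irreducible modules, and Billig, Futorny and Molev [BFM] found the irreducible highest weight modules with finite dimensional weight spaces. Beyond highest weight modules, the only classification known to us is that of [ZTX], for $\mathfrak g=\mathfrak{sl}_2$ and modules having a one dimensional weight space. The answer for current algebras is given in terms of evaluation homomorphisms, and outside type $A$ the Yangian has none.

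In this paper we solve the problem for every $\mathfrak g$. In Example (4.5) we construct modules $V(J,\Psi,x)$. Here $J$ is a subdiagram whose components have type $A$ or $C$, $\Psi$ is a tuple of rational functions of an explicit form, and $x$ is a point of $\mathbb C^J/\mathbb Z^J$ outside explicit hypersurfaces. Theorem (5.5) says that these modules and their twists by the Weyl group are all the irreducible $Y$-modules with finite dimensional weight spaces, and it lists each isomorphism class exactly once.

The method comes from Eswara Rao's classification [E] of integrable modules for toroidal Lie algebras, which builds on Chari's paper [C]. Finite dimensionality of the weight spaces is used there in two ways. It produces a highest weight vector, since otherwise infinitely many constituents would share a weight ([E], Lemmas 2.6 and 2.8). It then produces polynomials that kill this vector, so that a cofinite ideal kills the module ([E], Lemma 3.7). We free the first argument from integrability and apply the second to the associated graded module of a $Y$-module.

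Section 1 fixes notation and recalls the facts about Yangians that we use. In Section 2 we show that an irreducible module has a top with respect to a suitable parabolic subalgebra (Proposition 2.4). Section 3 contains the cofinite ideal argument (Lemma 3.1) and singles out the highest weights that we need. In Section 4 we construct the modules by Mathieu's localization. Lemma 3.1 is what keeps their weight spaces finite dimensional. Section 5 proves the classification, using the theorems of Fernando and Mathieu for $\mathfrak g$ as stated in (5.1).

The same question can be asked for quantum loop algebras. Our proofs use the locally nilpotent adjoint action of root vectors on $Y$ and do not cover that case.

## Section 1

All vector spaces are complex, and $\mathbb N=\{0,1,2,\dots\}$. Fix a Cartan subalgebra $\mathfrak h$ of $\mathfrak g$, with roots $\Delta$, positive roots $\Delta^+$, simple roots $\alpha_i$ $(i\in I)$, root lattice $Q$ and Weyl group $W$. Put $Q^+=\sum\mathbb N\alpha_i$. Let $(\,,\,)$ be an invariant form that is positive definite on $\mathbb RQ$, and let $d_i=(\alpha_i,\alpha_i)/2$. Choose root vectors $e_\alpha$ and write $f_\alpha=e_{-\alpha}$.

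A subset $J\subset I$ gives a lattice $Q_J$, a Weyl group $W_J$, a semisimple subalgebra $\mathfrak g_J$ and a standard parabolic subalgebra $\mathfrak p_J=\mathfrak l_J\oplus\mathfrak u_J$, with opposite nilradical $\mathfrak u_J^-$. Put $\mathrm{ht}_J(\sum n_i\alpha_i)=\sum_{i\notin J}n_i$.

Let $M=\bigoplus M_\mu$ be a weight module, with set of weights $\mathrm{wt}(M)$. We call $M$ *admissible* if all $M_\mu$ are finite dimensional, and *bounded* if their dimensions are bounded. A nonzero admissible module is *cuspidal* if every root vector acts injectively. The spaces $\bigoplus_{\gamma\in Q_J}M_{\mu+\gamma}$ are the *$J$-layers* of $M$.

**(1.1) The Yangian.** The algebra $Y$ has generators $x^\pm_{i,r},\xi_{i,r}$ $(i\in I,\ r\in\mathbb N)$. The relations are
$$[\xi_{i,r},\xi_{j,s}]=0,\qquad [\xi_{i,0},x^\pm_{j,s}]=\pm(\alpha_i,\alpha_j)x^\pm_{j,s},\qquad [x^+_{i,r},x^-_{j,s}]=\delta_{ij}\xi_{i,r+s},$$
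$$[z_{i,r+1},x^\pm_{j,s}]-[z_{i,r},x^\pm_{j,s+1}]=\pm\tfrac12(\alpha_i,\alpha_j)(z_{i,r}x^\pm_{j,s}+x^\pm_{j,s}z_{i,r})\qquad(z=\xi\text{ or }x^\pm),$$
and the symmetrized Serre relations. The facts in (1.1) and (1.2) are standard; see [D], [Le] and Chapter 12 of [CP].

The generators with $r=0$ generate $U(\mathfrak g)$, with $\xi_{i,0}=d_i\alpha_i^\vee$. The algebra $Y$ is a Hopf algebra in which $\mathfrak g$ is primitive. We have $Y=Y^-Y^0Y^+$, where the three factors are generated by the $x^-_{i,r}$, the $\xi_{i,r}$ and the $x^+_{i,r}$.

Give degree $r$ to the generators with second index $r$. This defines a filtration $F_kY$ with $\mathrm{gr}\,Y\cong U(\mathfrak g[t])$, and the symbols of $x^\pm_{i,r}$ and $\xi_{i,r}$ are nonzero multiples of $e_{\pm\alpha_i}t^r$ and $\alpha_i^\vee t^r$. Induction on $k$ shows that each $\mathrm{ad}\,e_\alpha$ is locally nilpotent on $Y$.

Hence each $w\in W$ lifts to an automorphism of $Y$, a product of exponentials. We fix one lift for each $w$. The corresponding twist $M^w$ of a module $M$ has weights $w(\mathrm{wt}(M))$.

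The Yangian $Y_J$ of $\mathfrak g_J$ maps to $Y$. It is the tensor product of the $Y_K$, where $K$ runs through the connected components of $J$.

**(1.2) Highest weight modules.** Put $\xi_i(u)=1+\sum_r\xi_{i,r}u^{-r-1}$, and let $\Psi=(\Psi_i)_{i\in I}$ with $\Psi_i=1+\sum_r\psi_{i,r}u^{-r-1}$. A vector $v\ne0$ is a *highest weight vector of weight $\Psi$* if all $x^+_{i,r}$ kill it and $\xi_i(u)v=\Psi_iv$. Its $\mathfrak h$-weight will always be denoted by $\lambda$, so that $\lambda(\alpha_i^\vee)=\psi_{i,0}/d_i$.

There is a unique irreducible module $L(\Psi)$ with such a vector $v$. We write $L_J(\Psi)$ for the corresponding $Y_J$-module. We shall use the following facts.

(a) In any module, the vectors killed by all $x^+_{i,r}$ form a $Y^0$-stable subspace. In $L(\Psi)$ this subspace is $\mathbb Cv$.

(b) The tensor product of highest weight vectors of weights $\Psi$ and $\Phi$ is a highest weight vector of weight $\Psi\Phi$. Thus $L(\Psi\Phi)$ is a subquotient of $L(\Psi)\otimes L(\Phi)$.

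(c) $L(\Psi)$ is finite dimensional if and only if $\Psi_i=P_i(u+d_i)/P_i(u)$ for monic polynomials $P_i$.

(d) $L(\Psi)$ has a nondegenerate symmetric form for which $x^+_{i,r}$ and $x^-_{i,r}$ are adjoint.

**(1.3) Lemma.** *The $J$-layer of $L(\Psi)$ containing $v$ is $Y_Jv\cong L_J(\Psi)\cong\bigotimes_KL_K(\Psi)$.*

**Proof.** The layer equals $Y_Jv$ because $L(\Psi)=Y^-v$. A nonzero $Y_J$-submodule of it contains a nonzero weight vector killed by the $x^+_{j,r}$ with $j\in J$. The other $x^+_{i,r}$ kill this vector for weight reasons, so it lies in $\mathbb Cv$. Hence $Y_Jv$ is irreducible. The outer tensor product of the $L_K(\Psi)$ is irreducible and has the same highest weight. [QED]

**(1.4) Rank one.** Let $I$ have one element, and write $d$ for $d_i$. For each $s\in\mathbb C$ there is an evaluation homomorphism $Y\to U(\mathfrak{sl}_2)$ that is the identity on $\mathfrak{sl}_2$. Under it, an $\mathfrak{sl}_2$-highest weight vector of weight $\kappa-1$ becomes a highest weight vector of weight
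$$\frac{u+a}{u+b+d},\qquad a=s+\frac{d\kappa}2,\quad b=s-\frac{d\kappa}2 .$$
Replacing $\kappa$ by $-\kappa$ exchanges $a$ and $b$.

We also need Tarasov's theorem ([T]; [Mo], Section 3.3). Let $\psi=\prod_{k=1}^m\frac{u+p_k}{u+q_k}$. The $p_k$ and the $q_k$ can be numbered so that, for each $k$, if the set $\{(p_l-q_{l'})/d: l,l'\ge k\}$ meets $\mathbb N$, then its least element in $\mathbb N$ is $(p_k-q_k)/d$. For such a numbering,
$$L(\psi)\cong\bigotimes_{k=1}^m L\Big(\frac{u+p_k}{u+q_k}\Big).$$

## Section 2

In this section $V$ is an irreducible admissible $Y$-module. Its weights lie in one coset of $Q$.

Since $\mathrm{ad}\,e_\alpha$ is locally nilpotent, the vectors of a $Y$-module that are killed by a power of $e_\alpha$ form a submodule. So $e_\alpha$ is either injective or locally nilpotent on $V$. Let $\Delta(V)$ be the set of roots $\alpha$ for which it is injective. Lemmas 2.2 and 2.3 follow the treatment of Lie algebras in [F] and [DMP].

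**(2.1)** Suppose that $e_\alpha$ is locally nilpotent on a weight module $M$ for $\mathfrak h+\mathbb Ce_\alpha+\mathbb Cf_\alpha$, and that $\mathrm{Re}(\mu,\alpha)>0$. Then $f_\alpha$ is injective on $M_\mu$. Indeed, a nonzero vector in the kernel would generate a finite dimensional $\mathfrak{sl}_2$-module with lowest weight $\mu(\alpha^\vee)$.

**(2.2) Lemma.**

1. *Let $\mu\in\mathrm{wt}(V)$. Then $\alpha\in\Delta(V)$ if and only if $\mu+\mathbb N\alpha$ contains infinitely many weights of $V$.*
2. *Every root in the convex cone spanned by $\Delta(V)$ belongs to $\Delta(V)$.*
3. *If neither $\alpha$ nor $-\alpha$ is in $\Delta(V)$, the reflection $s_\alpha$ preserves $\Delta(V)$.*

**Proof.** (1) One implication is clear. Suppose that $e_\alpha$ is locally nilpotent, and choose $\nu\in\mu+\mathbb N\alpha$ with $\mathrm{Re}(\nu,\alpha)\ge0$. Let $M$ be the $\mathfrak{sl}_2$-submodule generated by $V_\nu$. As $V_\nu$ is finite dimensional, $M$ has only finitely many weights in $\nu+\mathbb N\alpha$. The quotient $V/M$ does not have the weight $\nu$, so by (2.1) it has no weight in $\nu+\mathbb N\alpha$.

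(2) For such a root $\alpha$, some positive integer multiple $m\alpha$ is a sum of elements of $\Delta(V)$. Then $\mu+\mathbb Nm\alpha\subset\mathrm{wt}(V)$, and (1) applies.

(3) The corresponding $\mathfrak{sl}_2$ acts locally finitely, so $s_\alpha$ preserves $\mathrm{wt}(V)$. Now use (1). [QED]

Let $\Delta^0(V)$ be the set of roots as in (3), and let $W_V$ be the group generated by their reflections. A parabolic subalgebra $\mathfrak p=\mathfrak l\oplus\mathfrak u$ with $\mathfrak h\subset\mathfrak l$ is *adapted* to $V$ if every root of $\mathfrak l$ lies in $\Delta(V)$ and no root of $\mathfrak u$ does.

**(2.3) Lemma.** *Adapted parabolic subalgebras exist, and they form one orbit of $W_V$.*

**Proof.** Let $C$ be the convex cone spanned by $\Delta(V)$, and put $E=C\cap(-C)$. The linear forms on $\mathbb RQ/E$ that are $\le0$ on $C$ make up a set with nonempty interior. Choose one, $\ell$, that vanishes at no root outside $E$. By Lemma 2.2(2), the roots with $\ell\ge0$ define an adapted parabolic subalgebra.

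Now let $\mathfrak p$ be any adapted one. The roots of $\mathfrak l$ are those in $\Delta(V)\cap(-\Delta(V))$. The roots of $\mathfrak u$ include every $\alpha\notin\Delta(V)$ with $-\alpha\in\Delta(V)$. Its remaining roots form a positive system of the root system $\Delta^0(V)$, and this positive system determines $\mathfrak p$. The group $W_V$ preserves $\Delta(V)$ and is transitive on these positive systems. [QED]

**(2.4) Proposition.** *Suppose that $\mathfrak p_J$ is adapted to $V$. Then the weight spaces in any one $J$-layer have the same dimension, and there is $\mu\in\mathrm{wt}(V)$ with $\mathrm{wt}(V)\subset\mu+Q_J-Q^+$.*

We call the $J$-layer of $\mu$ the *top layer*. If $J=\emptyset$, a common eigenvector of $Y^0$ in $V_\mu$ is a highest weight vector, so $V$ is some $L(\Psi)$.

**Proof.** For $j\in J$, both $e_{\alpha_j}$ and $f_{\alpha_j}$ are injective. This gives the first assertion. It also shows that they are bijective on every $\mathfrak g$-submodule of $V$, and hence on every quotient of $V$.

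Fix $\mu_0\in\mathrm{wt}(V)$. The set
$$X=\{\mu_0+\gamma:\ \gamma\in Q^+,\ \mathrm{Re}(\mu_0+\gamma,\gamma)\le0\}$$
is finite, because the form is positive definite. So $V_X=\bigoplus_{\nu\in X}V_\nu$ is finite dimensional. Put $M=U(\mathfrak g)V_X$.

**Claim.** $V/M$ has no weight in $\mu_0+Q^+$.

Otherwise take such a weight $\nu=\mu_0+\sum n_i\alpha_i$ with $\sum n_i$ minimal. Since $\nu\notin X$, there is an $i$ with $n_i>0$ and $\mathrm{Re}(\nu,\alpha_i)>0$. The operator $f_{\alpha_i}$ is injective on $(V/M)_\nu$: by the first paragraph if $i\in J$, and by (2.1) if $i\notin J$. So $\nu-\alpha_i$ is a weight of $V/M$, which contradicts minimality. This proves the Claim.

The root vectors of $\mathfrak u_J$ are locally nilpotent, so $U(\mathfrak u_J)V_X$ is finite dimensional by the PBW theorem. Therefore $\mathrm{ht}_J(\nu-\mu_0)$ is bounded above on $\mathrm{wt}(M)$. By the Claim it is bounded above on $\mathrm{wt}(V)\cap(\mu_0+Q^+)$. Let $\mu$ be a point of this set where it is largest. Then the weights of $Y^+V_\mu$ lie in $\mu+Q_J$, and $V=Y^-Y^0Y^+V_\mu$. [QED]

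## Section 3

We call $\Psi$ *rational* if each $\Psi_i$ is the expansion at infinity of a rational function. In that case $N_i$ denotes the degree of its reduced denominator.

Filter $L=L(\Psi)$ by the $\mathfrak g$-submodules $(F_kY)v$. Then $\mathrm{gr}\,L$ is a $\mathfrak g[t]$-module generated by the image $\bar v$ of $v$, and it has the same weight multiplicities as $L$. Part (3) of the next lemma is due to [BFM].

**(3.1) Lemma.**

1. *Let $\Psi$ be rational. Let $m\ge1$ satisfy $m\ge\sum n_iN_i$ for every positive root $\sum n_i\alpha_i$. Then the cofinite ideal $t^m\mathfrak g[t]$ kills $\mathrm{gr}\,L$.*
2. *If $\Psi$ is rational and $L_J(\Psi)$ is bounded, then every $J$-layer of $L$ is bounded.*
3. *$L$ is admissible if and only if $\Psi$ is rational.*

**Proof.** We have $x^+_{j,s}x^-_{i,r}v=\delta_{ij}\psi_{i,r+s}v$. By (1.2)(a), a finite sum $\sum_rc_rx^-_{i,r}v$ is zero exactly when $\sum_rc_r\psi_{i,r+s}=0$ for all $s\ge0$. This says that $(\sum c_ru^r)\Psi_i$ is a polynomial. If $L_{\lambda-\alpha_i}$ is finite dimensional, a nontrivial relation of this kind exists, so $\Psi_i$ is rational.

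Now let $\Psi$ be rational. For $r\ge N_i$, the same criterion expresses $x^-_{i,r}v$ through the $x^-_{i,s}v$ with $s<r$. So $f_{\alpha_i}t^r$ kills $\bar v$. Taking brackets, we find that $f_\beta t^r$ kills $\bar v$ whenever $\beta=\sum n_i\alpha_i\in\Delta^+$ and $r\ge\sum n_iN_i$. The vector $\bar v$ is also killed by $t\mathfrak h[t]$ and by all $e_\beta t^r$ with $\beta\in\Delta^+$. Thus $t^m\mathfrak g[t]$ kills $\bar v$. Being an ideal, it kills $\mathrm{gr}\,L$. This proves (1).

By the PBW theorem,
$$\mathrm{gr}\,L=U\big(\mathfrak u_J^-\otimes\mathbb C[t]/(t^m)\big)\cdot U(\mathfrak l_J[t])\bar v .$$
The second factor has the multiplicities of $L_J(\Psi)$, by Lemma 1.3. The part of the first factor with a given value of $\mathrm{ht}_J$ is finite dimensional. This proves (2), and the case $J=\emptyset$ completes (3). [QED]

**(3.2) Definition.** Fix a node $i$ and put $d=d_i$. A rational function $\psi$ has *defect* $0$ at this node if $\psi=P(u+d)/P(u)$ for a monic polynomial $P$. It has *defect* $1$ if it does not have defect $0$ and
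$$\psi=\frac{P(u+d)}{P(u)}\cdot\frac{u+a}{u+b+d}\tag{$*$}$$
for a monic polynomial $P$ and some $a,b\in\mathbb C$. The expression $(*)$ is *reduced* if $P(-a)P(-b)\ne0$.

If $\Psi_i$ has the form $(*)$, then $\lambda(\alpha_i^\vee)=\deg P+(a-b)/d-1$.

**(3.3) Lemma.** *Let $I=\{i\}$, and let $\psi$ be rational with $\psi(\infty)=1$.*

1. *$L(\psi)$ is bounded and infinite dimensional if and only if $\psi$ has defect $1$.*
2. *If $\psi$ has defect $1$, it has a reduced expression for which $L(\psi)\cong L\big(\frac{P(u+d)}{P(u)}\big)\otimes L\big(\frac{u+a}{u+b+d}\big)$.*
3. *If moreover $\lambda(\alpha_i^\vee)\notin\mathbb Z$, it has only one reduced expression.*

In case (3) we put $\kappa(\psi)=(a-b)/d$. This number is congruent to $\lambda(\alpha_i^\vee)$ modulo $\mathbb Z$.

**Proof.** If $\psi$ has defect $1$, then $L(\psi)$ is bounded by (1.2)(b) and (1.4), and infinite dimensional by (1.2)(c).

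Conversely, let $L(\psi)$ be bounded and infinite dimensional. A tensor product of two infinite dimensional highest weight $\mathfrak{sl}_2$-modules is unbounded. So exactly one factor in Tarasov's theorem is infinite dimensional, and by the numbering it is the last. This gives $(*)$ and the tensor decomposition, with $a=p_m$, $b=q_m-d$ and
$$P(u)=\prod_{k<m}\ \prod_{0\le l<n_k}(u+q_k+ld),\qquad n_k=(p_k-q_k)/d .$$
Let $0\le l<n_k$. If $a=q_k+ld$, then $(p_m-q_k)/d=l$. If $b=q_k+ld$, then $(p_k-q_m)/d=n_k-l-1$. Both contradict the minimality of $n_k$. So the expression is reduced, and (1) and (2) follow.

For (3), let $(P,a,b)$ and $(P',a',b')$ be reduced expressions. The cosets $a+d\mathbb Z$ and $b+d\mathbb Z$ are distinct. Counting the zeros and poles of $\psi$ in each coset of $d\mathbb Z$ gives $a'\equiv a$ and $b'\equiv b$ modulo $d\mathbb Z$.

Suppose that $a'=a+kd$ with $k>0$. Comparing the factors with roots in $-a+d\mathbb Z$ shows that $(u+a)(u+a+d)\cdots(u+a'-d)$ divides $P$. Likewise, if $b'=b-kd$ with $k>0$, then $(u+b'+d)\cdots(u+b)$ divides $P$. Both are excluded. Exchanging the two expressions, we get $a=a'$ and $b=b'$, and then $P=P'$. [QED]

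**(3.4)** Return to arbitrary $\mathfrak g$, and let $\Psi$ be rational. Lemma 1.3 for $J=\{i\}$, Lemma 2.2(1) and (1.2)(c) show that $f_{\alpha_i}$ is locally nilpotent on $L(\Psi)$ if and only if $\Psi_i$ has defect $0$.

**(3.5) Definition.** A subset $J\subset I$ is *allowed* if each component $K$ of $J$ has type $A_n$ $(n\ge1)$ or $C_n$ $(n\ge2)$. The empty set is allowed.

For every such $K$ we fix, once and for all, an end node called *initial*. In type $C$ it is the long one. When dealing with a single $K$ we number its nodes $1,\dots,n$ along the diagram, starting from the initial node, and we put
$$\beta_j=\alpha_1+\dots+\alpha_j .$$
The roots $\beta_j$ $(j\in J)$ form a basis of $Q_J$. The coefficient of $\alpha_1$ in a root of $\mathfrak g_K$ is at most $1$, so the $f_{\beta_j}$ commute.

We call $\Psi$ *$J$-prenormal* if it is rational and the following conditions hold on every component $K$:

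- $\Psi_1$ has defect $1$;
- $\Psi_2,\dots,\Psi_n$ have defect $0$;
- $\lambda(\alpha_1^\vee)\in\frac12+\mathbb Z$ if $K$ has type $C$.

At the nodes outside $J$ only rationality is required.

A component $K$ is *special* if it has type $C$, or if it has type $A_1$ and $\lambda(\alpha_1^\vee)\notin\mathbb Z$. For special $K$ put $\kappa_K=\kappa(\Psi_1)$, which is not zero. A $J$-prenormal $\Psi$ is *$J$-normal* if every $\kappa_K$ has positive real part, or has real part zero and positive imaginary part.

**(3.6) Lemma.** *If $\Psi$ is $J$-prenormal, then every $f_{\beta_j}$ is injective on $L(\Psi)$.*

**Proof.** Work in one component. By (3.4) and Lemma 2.2(3), the set $\Delta(L(\Psi))$ contains $-\alpha_1$ and is stable under $s_{\alpha_2},\dots,s_{\alpha_n}$. The orbit of $\alpha_1$ under these reflections contains $\beta_j$ in type $A$, and $2\beta_j-\alpha_1$ in type $C$. Now use Lemma 2.2(2). [QED]

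**(3.7) Proposition.** *Let $\Psi$ be $J$-normal and let $K$ be a component of $J$. Then $L_K(\Psi)$ is a subquotient of $F\otimes B$, for $Y_K$-modules $F$ and $B$ with these properties.*

- *$F$ is finite dimensional.*
- *As a $\mathfrak g_K$-module, $B$ is irreducible with highest weight $c\,\omega_1$, where $\omega_1$ is the first fundamental weight.*
- *$c\notin\mathbb N$ and $c\equiv\lambda(\alpha_1^\vee)$ modulo $\mathbb Z$. In type $C$ we have $c=-\frac12$.*

**Proof.** Write $\Psi_1$ in the form $(*)$. In type $A$ put $\Phi_1=\frac{u+a}{u+b+d}$ and $c=(a-b)/d-1$. Then $c\notin\mathbb N$, since $\Psi_1$ does not have defect $0$.

In type $C$ use the reduced expression. Normality gives $(a-b)/d\in\frac12+\mathbb N$, so $\frac{u+a}{u+b+d/2}$ has defect $0$. Put $\Phi_1=\frac{u+b+d/2}{u+b+d}$ and $c=-\frac12$.

In both cases put $\Phi_j=1$ for $j\ge2$, and let $B=L_K(\Phi)$ and $F=L_K(\Psi/\Phi)$. By (1.2), $F$ is finite dimensional and $L_K(\Psi)$ is a subquotient of $F\otimes B$.

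For $\Phi$ we have $N_1=1$ and $N_j=0$ for $j\ge2$. So Lemma 3.1(1) applies to $\mathfrak g_K$ with $m=1$. Hence $\mathrm{gr}\,B$ is concentrated in degree $0$, which means that the highest weight vector generates $B$ over $\mathfrak g_K$. A $\mathfrak g_K$-highest weight vector of lower weight would then be orthogonal to all of $B$ for the form (1.2)(d). There is therefore none, and $B$ is irreducible over $\mathfrak g_K$. [QED]

The modules $B$ are known. They are evaluation modules in type $A$ and oscillator modules in type $C$ (see [IKK]).

## Section 4

Throughout this section $J$ is allowed, and layers are $J$-layers.

**(4.1) Twisted localization.** We recall the construction of [M, Section 4]. It applies to any algebra with a family of commuting, locally ad-nilpotent elements.

The monomials $f^m=\prod_{j\in J}f_{\beta_j}^{m_j}$, $m\in\mathbb N^J$, form an Ore set $S$ in $Y$. Let $Y_S$ be the localization. The functor $DM=Y_S\otimes_YM$ is exact, and every vector of $DM$ has the form $f^{-m}w$ with $w\in M$. If the $f_{\beta_j}$ are injective on $M$, then $M\subset DM$. If they are bijective, then $M=DM$.

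For $y\in Y_S$, the function $m\mapsto f^{-m}yf^m$ on $\mathbb Z^J$ is a polynomial. Let $\Theta_x(y)$ be its value at $x\in\mathbb C^J$. The $\Theta_x$ are automorphisms of $Y_S$, and $\Theta_x\Theta_{x'}=\Theta_{x+x'}$.

For a $Y_S$-module $M$, let $M^x$ be the space of symbols $f^xw$ $(w\in M)$ with the action
$$y\cdot f^xw=f^x(\Theta_x(y)w).$$
The weight of $f^xw$ is that of $w$ minus $\sum x_j\beta_j$. We have $M^m\cong M$ for $m\in\mathbb Z^J$. Finally, put $D^xM=(DM)^x$. These constructions commute with restriction to $Y_J$ and to $\mathfrak g_J$.

**(4.2) Lemma.**

1. *If $M$ is an irreducible $Y$-module on which the $f_{\beta_j}$ are injective, then $D^xM$ is an irreducible $Y_S$-module.*
2. *Let $M$ be an irreducible weight $Y_S$-module and $M'$ a nonzero $Y$-submodule. Then $DM'=M$, and $M'$ meets every nonzero layer of $M$. Moreover, $M$ has at most one irreducible $Y$-submodule.*
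3. *The weight spaces in a layer of $D^xM$ all have the same dimension. It is at most the supremum of the dimensions in the corresponding layer of $M$, with equality if the $f_{\beta_j}$ are injective on $M$.*
4. *If $F$ is finite dimensional, then $D^x(F\otimes M)\cong F\otimes D^xM$.*

For Lie algebras, (4) is standard (compare [GS]).

**Proof.** (1) A nonzero $Y_S$-submodule of $DM$ meets $M$, so it contains $M$.

(2) We have $DM'=M$ by irreducibility. So each $w\in M$ satisfies $f^mw\in M'$ for some $m$. Hence $M'$ meets every nonzero layer and every nonzero $Y$-submodule.

(3) The $f_{\beta_j}$ are bijective on $DM$ and the $\beta_j$ generate $Q_J$, so the dimension is constant on a layer. Any finite set of vectors in a weight space of $DM$ is carried by some $f^m$ into the image of one weight space of $M$. This gives the bound. If $M\subset DM$, the reverse inequality is clear.

(4) Each $f_{\beta_j}$ is nilpotent on $F$. So the coproduct extends to a homomorphism $\delta:Y_S\to\mathrm{End}(F)\otimes Y_S$, and $D(F\otimes M)=F\otimes DM$. Put
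$$R_x=\prod_j\big(1+f_{\beta_j}\otimes f_{\beta_j}^{-1}\big)^{x_j}\in\mathrm{End}(F)\otimes Y_S,$$
where the binomial series terminate. For integral $x$ we have $\delta(f^x)=(1\otimes f^x)R_x$, and therefore
$$\delta(\Theta_xy)=R_{-x}\,(1\otimes\Theta_x)(\delta y)\,R_x .$$
Both sides are polynomial in $x$, so the identity holds for all $x$. Thus $R_x$ gives the isomorphism. [QED]

**(4.3) Example.** Let $K$ and $B$ be as in Proposition 3.7, and let $x\in\mathbb C^K$. We describe $D^xB$ as a $\mathfrak g_K$-module. Write $\partial_j=\partial/\partial y_j$.

In type $A_n$ we have $B=\mathbb C[y_1,\dots,y_n]$. Up to scalars, the root vectors act by
$$f_{\beta_j}=y_j,\qquad y_j\partial_k\ \ (j\ne k),\qquad e_{\beta_j}=\Big(c-\sum_ky_k\partial_k\Big)\partial_j .$$
In type $C_n$, $B$ is the even part of $\mathbb C[y_1,\dots,y_n]$. The root vectors act by $y_jy_k$, $\partial_j\partial_k$ and $y_j\partial_k$ $(j\ne k)$, and $f_{\beta_j}=y_1y_j$.

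In both types the $y_j\partial_k$ are the root vectors for the nodes $2,\dots,n$, and the weight spaces of $B$ are one dimensional. The module $D^xB$ is spanned by the monomials $y^z=\prod_jf_{\beta_j}^{x_j+m_j}$, $m\in\mathbb Z^n$. The same differential operators act on it, because their conjugates by $y^z$ are polynomial in $z$.

Define the *exponents* of $x$ to be the numbers
$$x_1,\ \dots,\ x_n,\quad x_1+\dots+x_n-\lambda(\alpha_1^\vee)\qquad\text{in type }A_n,$$
$$2x_1+x_2+\dots+x_n,\quad x_2,\ \dots,\ x_n\qquad\text{in type }C_n .$$
Modulo $\mathbb Z$ these are $z_1,\dots,z_n$ and, in type $A$, also $z_1+\dots+z_n-c-1$. We call $x$ *regular* if none of its exponents is an integer.

If $x$ is regular, the formulas show that $D^xB$ is cuspidal. If an exponent is an integer, the monomials for which the corresponding quantity is $\ge0$ span a $\mathfrak g_K$-submodule $B'$. In that case there is a root $\beta$ such that $e_\beta$ is locally nilpotent on $B'$ and $f_\beta$ is locally nilpotent on $D^xB/B'$. Take $f_\beta=y_j$ in type $A$ and $f_\beta=y_j^2$ in type $C$ when the quantity is $z_j$, and take $f_\beta=y_1$ in the remaining case.

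**(4.4) Proposition.** *Let $\Psi$, $K$ and $B$ be as in Proposition 3.7, and let $x\in\mathbb C^K$.*

1. *A root vector that is injective on $D^xB$ is injective on $D^xL_K(\Psi)$.*
2. *$D^xL_K(\Psi)$ is cuspidal if and only if $x$ is regular.*

**Proof.** Write $L_K(\Psi)=M_1/M_2$ with $M_2\subset M_1\subset F\otimes B$. By Lemma 4.2(4),
$$D^xL_K(\Psi)=D^xM_1/D^xM_2,\qquad D^xM_1\subset F\otimes D^xB .$$
This quotient is nonzero by Lemma 3.6.

A root vector that is injective on $D^xB$ is injective on $F\otimes D^xB$, since it is nilpotent on $F$. Each $D^xM_k$ has constant finite multiplicity, so the root vector is bijective on both. It is then bijective on the quotient. This proves (1) and one half of (2).

If $x$ is not regular, $F\otimes B'$ induces a $\mathfrak g_K$-submodule of $D^xL_K(\Psi)$ on which $e_\beta$ is locally nilpotent, with $f_\beta$ locally nilpotent on the quotient. If $e_\beta$ is injective, this submodule is zero, and then $f_\beta$ is not injective. [QED]

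**(4.5) Example.** Let $\Psi$ be $J$-normal. Let $x\in\mathbb C^J$ be *regular*, meaning that its restriction $x_K$ to each component is regular. Define
$$V(J,\Psi,x)=D^xL(\Psi).$$
Up to isomorphism it depends only on $x$ modulo $\mathbb Z^J$. For $J=\emptyset$ it is $L(\Psi)$.

**(4.6) Theorem.** *$V=V(J,\Psi,x)$ is an irreducible admissible $Y$-module, and $\mathfrak p_J$ is adapted to it. Its multiplicities are*
$$\dim V_{\nu-\sum x_j\beta_j}=\max_{\gamma\in Q_J}\dim L(\Psi)_{\nu+\gamma}.$$

**Proof.** Each $L_K(\Psi)$ is bounded, by Proposition 3.7 and Example 4.3. By Lemma 3.1(2), every layer of $L(\Psi)$ is bounded. Lemmas 3.6 and 4.2 now give admissibility, the formula, and irreducibility over $Y_S$.

The function $\mathrm{ht}_J$ is bounded above on the weights of $V$, measured from any fixed weight. So the root vectors of $\mathfrak u_J$ are locally nilpotent. The top layer is $\bigotimes_KD^{x_K}L_K(\Psi)$, which is cuspidal over $\mathfrak g_J$ by Proposition 4.4.

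Let $\alpha$ be a root of $\mathfrak g_J$. The vectors killed by a power of $e_\alpha$ form a $Y$-submodule that meets the top layer in $0$. By Lemma 4.2(2) this submodule is zero. So $e_\alpha$ is injective on $V$.

In particular, $e_{\beta_j}$ and $f_{\beta_j}$ are both injective on any $Y$-submodule, so $f_{\beta_j}$ is bijective on it. Every $Y$-submodule is therefore a $Y_S$-submodule, and $V$ is irreducible. [QED]

The next lemma explains the sign condition in Definition 3.5. Let $\varepsilon_K\in\mathbb Z^J$ be the unit vector at the initial node of $K$.

**(4.7) Lemma.** *Let $\Psi$ be $J$-prenormal, and suppose that the layers of $L(\Psi)$ are bounded. Let $K$ be special and put $\kappa=\kappa_K$. Then there is a $J$-prenormal $\Psi'$ with*
$$D^{\kappa\varepsilon_K}L(\Psi)\cong DL(\Psi'),\qquad \kappa(\Psi'_1)=-\kappa,\qquad \Psi'_j=\Psi_j\ \ (j\in J\setminus K).$$
*The layers of $L(\Psi')$ are bounded.*

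**Proof.** The module $M=D^{\kappa\varepsilon_K}L(\Psi)$ is irreducible over $Y_S$ and has bounded layers. Let $(P,a,b)$ be the reduced expression of $\Psi_1$, and put $Y_1=Y_{\{1\}}$. By Lemmas 1.3 and 3.3, $Y_1v\cong F\otimes B$. Here $F=L\big(P(u+d)/P(u)\big)$, and $B$ is the Verma module of $\mathfrak{sl}_2$ with highest weight $\kappa-1$, on which $Y_1$ acts by evaluation.

Consider the $Y_1$-submodule
$$N=f_{\alpha_1}^{\kappa}\,\mathbb C[f_{\alpha_1}^{\pm1}]\,Y_1v\subset M .$$
By Lemma 4.2(4) in rank one, $N\cong F\otimes D^\kappa B$. If $v_B$ is the highest weight vector of $B$, then $f_{\alpha_1}^\kappa v_B$ is an $\mathfrak{sl}_2$-highest weight vector of weight $-\kappa-1$. The algebra $Y_1$ acts on $D^\kappa B$ through the same evaluation homomorphism as on $B$. By (1.4) and (1.2)(b), $N$ contains a $Y_1$-highest weight vector $v_1$ of weight
$$\psi'=\frac{P(u+d)}{P(u)}\cdot\frac{u+b}{u+a+d}.$$
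This expression is reduced, so $\psi'$ has defect $1$ and $\kappa(\psi')=-\kappa$.

For every node $i$ other than $1$, the element $x^+_{i,r}$ commutes with $f_{\alpha_1}$ and kills $Y_1v$. So it kills $N$. For $j\in J\setminus K$, the series $\xi_j(u)$ commutes with $Y_1$, so it acts on $N$ by $\Psi_j$.

Consider the vectors of $M$ that have the $\mathfrak h$-weight of $v_1$, are killed by all $x^+_{i,r}$, and have eigenvalue $\psi'$ for $\xi_1(u)$ and $\Psi_j$ for $\xi_j(u)$, $j\in J\setminus K$. They form a nonzero finite dimensional space, which is $Y^0$-stable by (1.2)(a). It contains a highest weight vector, of weight $\Psi'$ say. Then $L(\Psi')$ is a subquotient of $M$. So its layers are bounded, and $\Psi'$ is rational.

It remains to check the defects of $\Psi'_2,\dots,\Psi'_n$ when $K$ has type $C$. The $\mathfrak g_K$-module $L_K(\Psi')$ is bounded, and its weights are not integral on $\alpha_1^\vee$. By the facts (5.1)(1) and (5.1)(4) quoted below, it has finite length, and $f_{\alpha_2},\dots,f_{\alpha_n}$ are locally nilpotent on each composition factor. By (3.4) these defects are $0$.

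So $\Psi'$ is $J$-prenormal. By Lemma 3.6, $DL(\Psi')$ is a nonzero $Y_S$-subquotient of $M$, and hence it is isomorphic to $M$. [QED]

## Section 5

We first state the results about finite dimensional Lie algebras that we use.

**(5.1) Theorem** ([F]; [M], Sections 3, 4, 6, 8 and 9). *Let $\mathfrak k$ be a simple Lie algebra, and let $L_{\mathfrak k}(\mu)$ denote its irreducible highest weight modules.*

1. *A bounded $\mathfrak k$-module whose weights lie in one coset of the root lattice has finite length.*
2. *If $\mathfrak k$ has an irreducible cuspidal module, it has type $A$ or $C$.*
3. *In these types, with the numbering (3.5), every irreducible cuspidal module is isomorphic to some $D^xL_{\mathfrak k}(\mu)$. Here $L_{\mathfrak k}(\mu)$ is bounded, the $f_{\beta_j}$ are injective on it, and $\mu(\alpha_j^\vee)\in\mathbb N$ for $j\ge2$.*
4. *In type $C_n$, $n\ge2$, if $L_{\mathfrak k}(\mu)$ is bounded and infinite dimensional, then $\mu(\alpha_1^\vee)\in\frac12+\mathbb Z$ and $\mu(\alpha_j^\vee)\in\mathbb N$ for $j\ge2$.*

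Mathieu phrases (3) by saying that the cuspidal module occurs in the coherent extension of such an $L_{\mathfrak k}(\mu)$. This means that it is a subquotient of some $D^xL_{\mathfrak k}(\mu)$. The form above follows, since $D$ is exact and $D^xL_{\mathfrak k}(\mu)$ is irreducible over the localized algebra.

We also use that an irreducible admissible module for a direct sum of simple Lie algebras is an outer tensor product of such modules ([BLL], Proposition 3.4).

**(5.2) Theorem.** *Let $V$ be an irreducible admissible $Y$-module to which $\mathfrak p_J$ is adapted. Then $J$ is allowed, and $V\cong V(J,\Psi,x)$ for some $J$-normal $\Psi$ and regular $x$.*

**Proof.** Let $T$ be the top layer given by Proposition 2.4. Every $\mathfrak g_J$-submodule of $T$ is zero or cuspidal, and has constant multiplicity. So $T$ has finite length, and its composition factors are outer tensor products of irreducible cuspidal $\mathfrak g_K$-modules. By (5.1)(2), $J$ is allowed.

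Choose an irreducible $\mathfrak g_J$-submodule of $T$. By (5.1)(3) it is $D^xL_{\mathfrak g_J}(\mu)$, with $\mu(\alpha_j^\vee)\in\mathbb N$ at all the non-initial nodes of $J$.

The $f_{\beta_j}$ are bijective on $V$. So $V$ and $V^{-x}$ are irreducible $Y_S$-modules, and their layers are bounded. The top layer $T^{-x}$ of $V^{-x}$ contains $L_{\mathfrak g_J}(\mu)$. It has a finite filtration by outer tensor products of bounded $\mathfrak g_K$-modules, so it has finite length by (5.1)(1).

Let $V'\subset V^{-x}$ consist of the vectors killed by a power of each $e_\alpha$, $\alpha\in\Delta^+$, and by a power of each $f_{\alpha_j}$, for $j$ a non-initial node of $J$. This is a $Y$-submodule. It is nonzero because it contains $L_{\mathfrak g_J}(\mu)$.

**Claim 1.** $V'$ contains an irreducible $Y$-submodule $L$.

Choose a nonzero submodule $V_1\subset V'$ for which $T_1=V_1\cap T^{-x}$ has least length. By Lemma 4.2(2), $T_1\ne0$. Put $L=YT_1$. By minimality, a nonzero submodule of $L$ meets $T^{-x}$ in all of $T_1$, so it equals $L$.

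**Claim 2.** $L\cong L(\Psi)$ for some $J$-prenormal $\Psi$.

No positive root lies in $\Delta(L)$, so $\mathfrak p_\emptyset$ is adapted to $L$. By Proposition 2.4, $L\cong L(\Psi)$, and $\Psi$ is rational by Lemma 3.1. At the non-initial nodes of $J$ the defect is $0$, by (3.4). At an initial node, $f_{\alpha_1}$ is injective and $Y_{\{1\}}v$ is bounded, so the defect is $1$ by Lemma 3.3. In type $C$ we have $\lambda(\alpha_1^\vee)\in\mu(\alpha_1^\vee)+\mathbb Z=\frac12+\mathbb Z$, by (5.1)(4). This proves Claim 2.

Lemma 4.2(2) gives $V^{-x}=DL$, so $V\cong D^xL(\Psi)$. If some $\kappa_K$ has the wrong sign, Lemma 4.7 gives $V\cong D^{x-\kappa_K\varepsilon_K}L(\Psi')$. This corrects the sign and leaves the other components unchanged. After finitely many such steps, $\Psi$ is $J$-normal.

Finally, $T\cong\bigotimes_KD^{x_K}L_K(\Psi)$ is cuspidal, so $x$ is regular by Proposition 4.4(2). [QED]

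**(5.3) Proposition.** *$V(J,\Psi,x)\cong V(J,\Psi',x')$ if and only if $\Psi=\Psi'$ and $x-x'\in\mathbb Z^J$.*

**Proof.** The condition is sufficient by (4.1). Conversely, an isomorphism of $Y$-modules between these two modules is also $Y_S$-linear. With $\eta=x-x'$ we obtain
$$D^\eta L(\Psi)\cong DL(\Psi').$$
The highest weight vector $v'$ of $L(\Psi')$ then lies in the top layer $\bigotimes_KD^{\eta_K}L_K(\Psi)$.

Fix a component $K$. The vector $v'$ is killed by $e_{\alpha_1}$. By (1.2)(c) it generates a finite dimensional module for the nodes $2,\dots,n$. Hence neither $e_{\alpha_1}$ nor any root vector for these nodes is injective on $D^{\eta_K}L_K(\Psi)$. By Proposition 4.4(1), none of them is injective on $D^{\eta_K}B$. The formulas of Example 4.3 give three cases.

**Case 1.** In type $A_n$ with $n\ge2$, all $\eta_j$ are integers.

**Case 2.** In type $A_1$, $\eta_1$ is congruent to $0$ or to $\lambda(\alpha_1^\vee)$ modulo $\mathbb Z$.

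**Case 3.** In type $C_n$, the numbers $2\eta_1,\eta_2,\dots,\eta_n$ are integers.

Therefore $\eta\equiv\sum_{K\in\mathcal K}\kappa_K\varepsilon_K$ modulo $\mathbb Z^J$, for some set $\mathcal K$ of special components. Apply Lemma 4.7 once for each $K\in\mathcal K$. This gives $D^\eta L(\Psi)\cong DL(\Psi'')$, where $\Psi''$ has $-\kappa_K$ in place of $\kappa_K$ for $K\in\mathcal K$, and $\Psi''=\Psi$ if $\mathcal K$ is empty.

Now $L(\Psi')$ and $L(\Psi'')$ are irreducible $Y$-submodules of the same irreducible $Y_S$-module. By Lemma 4.2(2), $\Psi'=\Psi''$. Since $\Psi$ and $\Psi'$ are both normal, $\mathcal K$ is empty. [QED]

It remains to account for the Weyl group. Let $I_0(J,\Psi)$ be the set of nodes $i\notin J$ that are not joined to $J$ and at which $\Psi_i$ has defect $0$.

**(5.4) Lemma.** *For $V=V(J,\Psi,x)$ and $I_0=I_0(J,\Psi)$ we have $W_V=W_{I_0}$.*

**Proof.** Let $i\notin J$, so that $\alpha_i\notin\Delta(V)$.

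Suppose that $i$ is joined to some $j\in J$. Then $s_{\alpha_i}$ carries $\alpha_j\in\Delta(V)$ to a root of $\mathfrak u_J$. By Lemma 2.2(3), $-\alpha_i\in\Delta(V)$.

Suppose that $i$ is not joined to $J$. Then $f_{\alpha_i}$ commutes with $S$, so a power of it kills $f^xv$ if and only if it kills $v$. By (3.4), $-\alpha_i\notin\Delta(V)$ exactly when $i\in I_0$.

Thus $W_{I_0}\subset W_V$, and $-\alpha_i\in\Delta(V)$ for every $i\notin I_0$.

The Lie algebra $\mathfrak u_{I_0}$ is generated by the irreducible $\mathfrak l_{I_0}$-modules with lowest weights $\alpha_i$, $i\notin I_0$. So its roots lie in the convex cone spanned by the orbits $W_{I_0}\alpha_i$. By Lemma 2.2, their negatives lie in $\Delta(V)$. Hence $\Delta^0(V)\subset Q_{I_0}$. [QED]

**(5.5) Theorem.** *Let $\mathfrak g$ be any finite dimensional complex simple Lie algebra. Consider the quadruples $(J,\Psi,x,w)$ in which*

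1. *$J\subset I$ has only components of type $A$ or $C$;*
2. *$\Psi$ is a $J$-normal tuple of rational functions, as in (3.5);*
3. *$x\in\mathbb C^J/\mathbb Z^J$ is regular, as in (4.3);*
4. *$w\in W$ has minimal length in its coset $wW_{J\cup I_0(J,\Psi)}$.*

*Then $(J,\Psi,x,w)\mapsto V(J,\Psi,x)^w$ is a bijection onto the set of isomorphism classes of irreducible weight $Y$-modules with finite dimensional weight spaces.*

**Proof.** These modules are irreducible and admissible by Theorem 4.6.

Let $V$ be irreducible and admissible. By Lemma 2.3, its adapted parabolic subalgebras are all $W$-conjugate to $\mathfrak p_J$ for one and the same $J$. Let
$$\Omega=\{w\in W:\ w\mathfrak p_J\text{ is adapted to }V\}.$$
Both $J$ and $\Omega$ depend only on $V$.

By Theorem 4.6, an isomorphism $V\cong V(J',\Psi,x)^w$ forces $J'=J$ and $w\in\Omega$. Conversely, for each $w\in\Omega$, Theorem 5.2 and Proposition 5.3 give exactly one pair $(\Psi,x)$ with $V\cong V(J,\Psi,x)^w$.

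For this pair, Lemmas 2.3 and 5.4 give
$$\Omega=W_V\,w\,W_J=w\,W_{I_0}W_J=w\,W_{J\cup I_0},\qquad I_0=I_0(J,\Psi).$$
The last equality holds because $I_0$ is not joined to $J$. So condition (4) says that $w$ is the shortest element of $\Omega$. A coset of a standard parabolic subgroup has exactly one shortest element. [QED]

**(5.6) Remark.** Taking $J=I$, we see that $Y$ has irreducible cuspidal modules exactly in types $A$ and $C$. By Proposition 3.7 and Lemma 4.2(4), each of them is a subquotient of $F\otimes D^xB$. Here $F$ is finite dimensional and irreducible, and $D^xB$ has one dimensional weight spaces.

For $\mathfrak g=\mathfrak{sl}_2$, Lemma 3.3(2) shows that each of them is a full tensor product of this kind. Choosing $a$ and $b$ generic, we see that every positive integer occurs as the common dimension of the weight spaces. Modules for which this dimension is one or two appear in [ZTX].
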